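\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\un}{\mathbf 1}
\newcommand{\sd}{\mathsf d}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Exact tails and extremal statistics of the\\ continuous Anderson hamiltonian in $d\le 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

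\begin{abstract}
We compute the left tails of the first two eigenvalues of the Anderson hamiltonian with white noise potential on $(-L,L)^d$, $d\le3$, up to a factor $1+o(1)$ and uniformly in $L$. We do the same for the integrated density of states. In $d=2,3$ only logarithmic asymptotics were known. As $L\to\infty$, we show that the lowest eigenvalues form a Poisson point process and that the eigenfunctions are exponentially localised, with a deterministic shape. This settles two conjectures of Hsu and Labb\'e, the first of which needs a corrected centring. We also identify the exponential rate of the tail of every eigenvalue.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This article studies the bottom of the spectrum of the continuous Anderson hamiltonian
\[
\cH=-\Delta+\xi\qquad\text{on }(-L,L)^d\;,
\]
where $d\in\{1,2,3\}$, $L\ge1$ and $\xi$ is a white noise. All the results hold for Dirichlet and for periodic boundary conditions.

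In dimension $1$ the operator goes back to Fukushima and Nakao~\cite{FN}. In higher dimension it exists only after renormalisation. Following the two-dimensional periodic construction of Allez and Chouk~\cite{AC}, Labb\'e~\cite{Lab} proved two theorems valid for all $d\le3$; see~\cite{GUZ,MvZ} for other constructions. The first one says that, for a mollified noise $\xi_\eps$ and suitable constants $C_\eps$, the operators $-\Delta+\xi_\eps+C_\eps$ converge to an operator $\cH$ with discrete spectrum. We write $\lambda_{1,L}\le\lambda_{2,L}\le\dots$ for its eigenvalues and $\varphi_{n,L}$ for the normalised eigenfunctions. The second one says that for given $n$ and $L$, some constants $a>b>0$ and all large $x$,
\begin{equation}\label{Eq:Old}
e^{-ax^{2-d/2}}\le\P(\lambda_{n,L}<-x)\le e^{-bx^{2-d/2}}\;.
\end{equation}
Our aim is to turn \eqref{Eq:Old} into an exact equivalent, and to deduce the localisation in dimensions $2$ and $3$ that was anticipated in~\cite{Lab}.

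To our knowledge, the best results in these dimensions are logarithmic. Chouk and van Zuijlen~\cite{CvZ} for $d=2$, and Hsu and Labb\'e~\cite{HL} for $d\le3$, showed that $\log\P(\lambda_{1,L}<-x)\sim-\rho x^{2-d/2}$, with the constant $\rho$ defined below. The same asymptotics for the integrated density of states is due to Matsuda~\cite{Mat} and to Matsuda and van Zuijlen~\cite{MvZ}. This precision does not resolve the fluctuations of the eigenvalues. These were known for $d=1$, through the Riccati transform~\cite{McK,DL}, and were the subject of two conjectures in~\cite{HL} for $d=2,3$. The prefactor of the density of states has been predicted in physics by non-rigorous instanton computations~\cite{ZL,Car,BP}.

\medskip

At the precision we seek, the finite part of $C_\eps$ matters. Let $\varrho$ be an even smooth function with integral $1$, supported in the unit ball, and set $\varrho_\eps=\eps^{-d}\varrho(\cdot/\eps)$ and $\xi_\eps=\xi*\varrho_\eps$. Let $G$ be the Green's function of $-\Delta+1$ on $\R^d$ and $c_\eps=\int G\,(\varrho_\eps*\varrho_\eps)$. For $d=3$, let $\tilde c_\eps=c_\eps^{(1),1,1}+c_\eps^{(1),1,2}$ be the logarithmically divergent constant of~\cite[Sec.~4.1]{Lab}; for $d\le2$, let $\tilde c_\eps=0$. We take $C_\eps=0$ if $d=1$, and $C_\eps=c_\eps+\tilde c_\eps$ otherwise. Any other admissible choice shifts the spectrum by a constant.

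Let $Q$ be the positive radial solution in $H^1(\R^d)$ of $-\Delta Q+Q=Q^3$, and set
\[
\rho=\tfrac12\int Q^4\;,\qquad\sigma=\|\partial_1(Q^2)\|_{L^2}\;.
\]
The Hilbert--Schmidt operator $T=Q(-\Delta+1)^{-1}Q$ has eigenvalues
\[
1=\theta_0>\theta_1=\dots=\theta_d=\tfrac13>\theta_{d+1}\ge\theta_{d+2}\ge\dots>0\;.
\]
We define
\[
K_d=\frac{\sigma^d\,e^{-1-d/3}}{(2\pi)^{(d+1)/2}\sqrt{2\rho}}\;\prod_{i>d}\sqrt{\frac{1-\theta_i}{1-3\theta_i}}\;e^{-\theta_i}\;\in(0,\infty)
\]
and
\begin{equation}\label{Eq:nu}
\nu(x)=\begin{cases}
\pi^{-1}\,x^{1/2}\,e^{-\frac83x^{3/2}}&d=1\;,\\[2pt]
K_2\,x^{\frac32-\frac{\rho}{4\pi}}\,e^{-\rho x}&d=2\;,\\[2pt]
K_3\,e^{-\frac\rho{8\pi}}\,x^{2}\,e^{-\rho\sqrt x}&d=3\;.
\end{cases}
\end{equation}
Let $\pi_n(m)$ be the probability that a Poisson variable of mean $m$ is at least $n$. The integrated density of states $N$ is the deterministic non-decreasing function such that $(2L)^{-d}\#\{n:\lambda_{n,L}\le E\}\to N(E)$ almost surely at every continuity point $E$, under Dirichlet conditions~\cite{FN,MvZ}.

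\begin{theorem}\label{Th:Tail}
The following holds as $x\to\infty$.
\begin{enumerate}
\item For $n\in\{1,2\}$, uniformly over all $L\ge1$,
\[
\P(\lambda_{n,L}<-x)\sim\pi_n\big((2L)^d\nu(x)\big)\;.
\]
In particular, for fixed $L$ the two tails are equivalent to $(2L)^d\nu(x)$ and to $\frac12(2L)^{2d}\nu(x)^2$.
\item For fixed $L$, the law of $\lambda_{1,L}$ has a density $f_L$ near $-\infty$, and
\[
f_L(-x)\sim\|Q\|_{L^2}^2\,x^{1-d/2}\,(2L)^d\nu(x)\;.
\]
\item $N(-x)\sim\nu(x)$.
\end{enumerate}
\end{theorem}

For large $L$, let $x_L$ be the largest solution of $(2L)^d\nu(x_L)=1$, and let $y_{n,L}$ be a point where $|\varphi_{n,L}|$ is maximal.

\begin{theorem}\label{Th:Poisson}
The following holds as $L\to\infty$.
\begin{enumerate}
\item The sequence $\big(y_{n,L}/L,\ \|Q\|_{L^2}^2\,x_L^{1-d/2}(\lambda_{n,L}+x_L)\big)_{n\ge1}$ converges in law to the points of a Poisson process on $[-1,1]^d\times\R$ of intensity $2^{-d}dy\otimes e^u du$, listed by increasing $u$.
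\item For every $n$, in probability,
\[
x_L^{-d/4}\,|\varphi_{n,L}|\Big(y_{n,L}+\frac{\cdot}{\sqrt{x_L}}\Big)\to\frac{Q}{\|Q\|_{L^2}}\;,\qquad
\frac1{x_L}\,\xi\Big(y_{n,L}+\frac{\cdot}{\sqrt{x_L}}\Big)\to-Q^2\;,
\]
locally uniformly and in $H^{-2}_{\rm loc}$ respectively.
\item There are $c,C>0$ such that for every $n$, with probability tending to $1$,
\[
|\varphi_{n,L}(y)|\le C\,x_L^{d/4}\,e^{-c\sqrt{x_L}\,|y-y_{n,L}|}\qquad\text{for all }y\;.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Items 1 and 2 contain the two conjectures of~\cite{HL}, except for the centring. The one proposed there amounts to replacing $\nu(x)$ by $x^{d/2}e^{-\rho x^{2-d/2}}$. In units of the fluctuations it is off by a multiple of $\log\log L$, which is non-zero for $d=3$, and also for $d=2$ because $\rho>2\pi$. The latter bound follows from the strict isoperimetric inequality $4\pi\|Q^2\|_{L^2}^2<\|\nabla(Q^2)\|_{L^1}^2\le4\rho^2$.
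\end{remark}

Our last result makes the two constants in \eqref{Eq:Old} match for every $n$. Let
\[
\rho_n=\tfrac12\inf\big\{\|V\|^2_{L^2(\R^d)}:\ -\Delta-V\text{ has at least $n$ eigenvalues in }(-\infty,-1]\big\}\;.
\]

\begin{theorem}\label{Th:Rate}
For all $n\ge1$ and $L\ge1$, $\log\P(\lambda_{n,L}<-x)\sim-\rho_nx^{2-d/2}$ as $x\to\infty$. Moreover $\rho_1=\rho$, $\rho_2=2\rho$, and $n/(2\|G\|^2_{L^2})\le\rho_n\le n\rho$.
\end{theorem}

\begin{remark}
We do not obtain item 1 of Theorem~\ref{Th:Tail} for $n\ge3$. It would imply $\rho_n=n\rho$, a deterministic identity that we have not been able to decide for $d=2,3$. That identity would follow from the Lieb--Thirring conjecture at the exponent $2-d/2$, which holds for $d=1$~\cite{LT}; see~\cite{LT2} for recent progress in the plane.
\end{remark}

\begin{remark}
Two comparisons are in order. First, \cite[Th.~2]{HL} is stated with the rate $\rho$ for all $n$, its proof being written for $n=1$. Theorem~\ref{Th:Rate} shows that, at fixed $L$, it does not extend to $n\ge2$. Second, the density of $\lambda_{1,L}$ on the circle was studied in~\cite{CRR}. The expression usually quoted from that work has an extra factor $\frac13e^{-\sqrt x/2}$, which we do not find and have not traced. Our formula for $d=1$ agrees with the exactly known density of states~\cite{FN}.
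\end{remark}

Let us describe the proofs. By scaling, the question becomes whether an operator driven by a small noise $\beta\zeta$ has an eigenvalue below $-1$. The cheapest way to produce one is for $\beta\zeta$ to resemble a translate of $Q^2$. We call such a place a \emph{well}. We count the wells by the Kac--Rice formula, which takes care of the translation invariance, and we evaluate their intensity by a Laplace method. The marked wells form a point process with a finite range of dependence, and they determine the low spectrum up to negligible errors.

The singularity of the noise enters through a single function, the solution $w$ of $(H+1)w=1$, where $H$ is the rescaled operator. Conjugation by $w$ turns $H$ into a uniformly elliptic operator in divergence form. The relevant eigenvalue is then an analytic function of $w\in L^\infty$ and of an additional potential in $L^2$. This fits Borell's inequality, which writes the noise as a typical noise plus an $L^2$ function, up to very small probabilities. For the second eigenvalue, we combine nodal domains with the van den Berg--Kesten--Reimer inequality.

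Several of these ideas come from earlier work. The scaling is that of~\cite{AC,Lab}. The function $w$ is the landscape function of~\cite{FM}, and conjugating $\cH$ by a positive function is done in~\cite{GUZ,MvZ,Moe}. The Laplace method for singular SPDEs, with a non-degenerate minimiser, is developed in~\cite{FK}. Counting high maxima by Kac--Rice is classical~\cite{AW}. The reduction to local principal eigenvalues is modelled on the lattice theory of~\cite{BK}, where nodal domains are also used; see also~\cite{CLvZ}.

\subsection*{Organisation of the article}
Section~\ref{Sec:Setting} sets up the quadratic forms and the scaling. Section~\ref{Sec:Wells} computes the intensity of the wells and relates them to the spectrum. Section~\ref{Sec:Anderson} proves the theorems. Regularity structures are used only in the final Subsection~\ref{Sub:Models}.

\subsection*{Notations}
We write $\|\cdot\|$ for the $L^2$-norm, and $\|v\|_{H^1}^2=\|\nabla v\|^2+\|v\|^2$. We set $M=2\rho$, $Q_z=Q(\cdot-z)$ and $\phi_z=Q_z/\|Q\|$. The space $\X$ is either $\R^d$ or a flat torus, on which balls are identified with Euclidean ones. If $U$ is the whole torus, then $H^1_0(U)$ means $H^1(U)$. Constants $c,C>0$ may change from line to line. A quantity is $O(\beta^\infty)$ if it is $O(\beta^p)$ for every $p$.

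\section{The setting}\label{Sec:Setting}

\subsection{The function $Q$}

We use the following classical facts~\cite{Kwo,Lio,Wei}.
\begin{itemize}
\item[(Q1)] $Q$ is unique, smooth and strictly decreasing in $|y|$. It is $O(e^{-|y|})$, as are its derivatives. One has $\|Q\|_{H^1}^2=M$ and $\|Q\|^2=(2-d/2)\rho$.
\item[(Q2)] $\sqrt M\|v\|_{L^4}^2\le\|v\|_{H^1}^2$ for all $v\in H^1(\R^d)$. Any sequence with $\|v\|_{H^1}^2=M$ and $\|v\|_{L^4}^4\to M$ has a subsequence converging to $Q$ in $H^1$, up to translations and signs.
\item[(Q3)] The operator $-\Delta+1-3Q^2$ has exactly one negative eigenvalue, and its kernel is spanned by the $\partial_iQ$.
\end{itemize}
We have $TQ^2=Q^2$ and $T\partial_i(Q^2)=\frac13\partial_i(Q^2)$. With (Q3) and the Birman--Schwinger principle, this gives the description of the $\theta_i$ in the introduction. Let $(e_i)_{i\ge0}$ be a corresponding orthonormal basis, with $e_0=Q^2/\sqrt M$ and $e_i=\partial_i(Q^2)/\sigma$ for $1\le i\le d$. Let $S$ equal $(1-T)^{-1}$ on $e_0^\perp$ and $0$ on $e_0$, and set $A=T+TST$. The eigenvalues of $A$ are $\alpha_0=1$ and $\alpha_i=\theta_i/(1-\theta_i)$ for $i\ge1$. The key point is that
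\begin{equation}\label{Eq:Gap}
\alpha_{d+1}<1/2\;.
\end{equation}

\begin{lemma}\label{L:Stab}
For every $\tau>0$ there is $\gamma>0$ with the following property. If $\|h\|^2\le M+\gamma$, $v\ne0$ and $\int hv^2\ge(1-3\gamma)\|v\|_{H^1}^2$, then for some $z$ and some sign we have $\|h-Q_z^2\|\le\tau$ and $\big\|v/\|v\|\pm\phi_z\big\|\le\tau$.
\end{lemma}
\begin{proof}
Take a sequence of counterexamples with $\gamma\to0$ and $\|v\|^2_{H^1}=M$. Since $\int hv^2\le\|h\|\|v\|_{L^4}^2$, (Q2) allows us to assume that $v\to Q$ in $H^1$. Then $\liminf\langle h,Q^2\rangle\ge M$, so $\|h-Q^2\|\to0$, a contradiction.
\end{proof}

\subsection{Landscapes and forms}

Let $\zeta$ be a white noise on $\X$. For $\beta>0$ set
\[
H_\eps=-\Delta-\beta\zeta_\eps+\beta^2c_\eps+\beta^4\tilde c_\eps\;.
\]
We need one input from the theory of singular SPDEs. Its proof is postponed to Subsection~\ref{Sub:Models}.

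\begin{proposition}\label{P:Series}
Let $\X$ be a torus of side $R\ge100$. Set $w_{0,\eps}=1$, $w_{n,\eps}=0$ for $n<0$, and
\begin{equation}\label{Eq:Rec}
w_{n,\eps}=G*\big(\zeta_\eps w_{n-1,\eps}-c_\eps w_{n-2,\eps}-\tilde c_\eps w_{n-4,\eps}\big)\;,\qquad n\ge1\;.
\end{equation}
As $\eps\downarrow0$, each $w_{n,\eps}$ converges in probability in $L^\infty$ to a limit $w_n$. There are random variables $\Sigma_\eps$, converging in probability to some $\Sigma$, such that $\|w_{n,\eps}\|_\infty\le\Sigma_\eps^n$ for all $n$, and $\E[\Sigma^p]\le C_pR^d$ for all $p\ge1$.
\end{proposition}

Given $\beta$, we let $\eps\downarrow0$ along a sequence for which the countably many instances of this convergence used below hold almost surely.

\begin{definition}
A realisation of $\zeta$ has a \emph{landscape} $(w,V)$ on a bounded open set $O$ if there are smooth functions $w_\eps,V_\eps$ converging uniformly on $O$ to $w,V$, such that $\inf_O w>0$ and $H_\eps w_\eps=V_\eps w_\eps$ in $O$.
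\end{definition}

\begin{lemma}\label{L:Form}
Assume that $\zeta$ has a landscape $(w,V)$ on $O$. Let $U\subset O$ be open and $h\in L^2(\X)$. The operators $H_\eps$ built on the noise $\zeta+h/\beta$, with Dirichlet conditions on $U$, converge in the norm resolvent sense. The limit $H(U)$ has compact resolvent, and its form is
\begin{equation}\label{Eq:Form}
\cE(wv)=\int w^2\big(|\nabla v|^2+(V-h)v^2\big)\qquad\text{on }\cV(U)=wH^1_0(U)\;.
\end{equation}
\end{lemma}
\begin{proof}
An integration by parts gives \eqref{Eq:Form} at fixed $\eps$, with $w_\eps,V_\eps,h*\varrho_\eps$ in place of $w,V,h$. As $d\le3$, for every $\kappa>0$ we have $\|v\|_{L^4}^2\le\kappa\|\nabla v\|^2+C_\kappa\|v\|^2$. After adding a large multiple of $\int w_\eps^2v^2$, these forms in $v$ are therefore uniformly coercive on $H^1_0(U)$, and they converge in norm. So do their inverses. The embedding of $H^1_0(U)$ in $L^2$ is compact.
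\end{proof}

Being a limit of the $H_\eps$, the operator $H(U)$ does not depend on the landscape used to describe it. We denote its eigenvalues by $\lambda_n(U)$. They are non-increasing in $U$, and they depend only on the noise in an arbitrarily small neighbourhood of $\bar U$. By \eqref{Eq:Form} the form is local. For bounded Lipschitz $f$ and $u\in\cV(U)$, we have $fu\in\cV(U\cap\{f\neq0\})$ and
\begin{equation}\label{Eq:IMS}
\cE(fu)=\cE(u,f^2u)+\|u\nabla f\|^2\;.
\end{equation}
If $\sum f_i^2=1$, this gives the IMS formula $\cE(u)=\sum_i\big(\cE(f_iu)-\|u\nabla f_i\|^2\big)$.

If $\varphi$ is an eigenfunction, then $v=\varphi/w$ solves $-\mathrm{div}(w^2\nabla v)=fv$ in $U$ with $f\in L^2_{\rm loc}$. Since $2>d/2$, the De Giorgi--Moser estimates~\cite{Sta} give
\begin{equation}\label{Eq:DG}
\sup\nolimits_{B(y,1)}|v|\le C\|v\|_{L^2(B(y,2))}\;,
\end{equation}
where $v$ is extended by $0$. They give the same bound on a H\"older norm when $B(y,2)\subset U$. The constants depend only on $\inf w$, $\sup w$ and $\|f\|_{L^2(B(y,2))}$.

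\medskip

Say that $\zeta$ is \emph{small} on a torus if all the $w_{n,\eps}$ converge uniformly and if, for all small $\eps$, $\|w_{n,\eps}\|_\infty\le\beta^{-n/10}$ for all $n$. On a cube of side $R$, say that $\zeta$ is small if the periodic extension $\zeta^R$ of its restriction is small. By Proposition~\ref{P:Series}, this has probability tending to $1$ as $\beta\downarrow0$, uniformly over $100\le R\le\beta^{-6}$. For a small noise, $w_\eps=\sum_n\beta^nw_{n,\eps}$ solves $(H_\eps+1)w_\eps=1$. We thus get a landscape on the torus, or strictly inside the cube, with
\begin{equation}\label{Eq:Small}
V=\frac1w-1\;,\qquad\|w-1\|_\infty\le2\beta^{9/10}\;,\qquad\|w-1-\beta w_1-\beta^2w_2\|_\infty\le2\beta^{27/10}\;.
\end{equation}

We will combine this with Borell's inequality~\cite{Bor}. If $\cG$ is a Borel set of realisations with $\P(\cG)\ge1/2$, then
\begin{equation}\label{Eq:Borell}
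\P\big(\zeta=\zeta_0+k\ \text{ for some }\zeta_0\in\cG\text{ and }\|k\|\le u\big)\ge1-e^{-u^2/2}\;,\qquad u\ge0\;.
\end{equation}

\subsection{Scaling}\label{Sub:Scaling}

Let $G_a$ be the Green's function of $-\Delta+a$. Set $\zeta'=a^{-d/4}\zeta(\cdot/\sqrt a)$ and $\beta'=\beta a^{d/4-1}$, and let $H'_\eps$ be the corresponding operator. Under the dilation of space by $\sqrt a$, the operator $H_\eps$ becomes
\[
aH'_{\eps\sqrt a}+\beta^2\int(G-G_a)(\varrho_\eps*\varrho_\eps)+\beta^4(\tilde c_\eps-\tilde c_{\eps\sqrt a})\;.
\]
By~\cite[Sec.~4.1 and 4.4]{Lab}, $\tilde c_\eps$ is a multiple of $\log\eps$ up to $O(1)$, and $\tilde c_\eps-\tilde c_{\eps\sqrt a}$ converges as $\eps\downarrow0$. The limit is additive in $\log a$ and within $O(1)$ of a multiple of $\log a$, so it equals that multiple. As $a\to\infty$, the noise $\zeta'$ is small on the dilation of any given cube or torus with probability tending to $1$. Hence, for every $\beta$, almost surely $\zeta$ has a landscape on every bounded open set.

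Starting from $\beta=1$ and $\zeta=-\xi$, we obtain the following. Let $D$ be the cube $(-L\sqrt a,L\sqrt a)^d$, or the corresponding torus. From now on, let
\[
\beta=a^{d/4-1}\;,\qquad\beta\zeta=-a^{-1}\xi(\cdot/\sqrt a)\;.
\]
Then
\begin{equation}\label{Eq:Scale}
\lambda_{n,L}=a\lambda_n(D)+\mathfrak m(a)\;,\qquad
\mathfrak m(a)=\begin{cases}-\frac1{2\sqrt a}&d=1\;,\\[2pt]\frac1{4\pi}\log a&d=2\;,\\[2pt]\frac{\sqrt a-1}{4\pi}+\text{const}\cdot\log a&d=3\;.\end{cases}
\end{equation}
Given a large $x$, choose $a$ such that $x=a-\mathfrak m(a)$. Then $\{\lambda_{n,L}<-x\}=\{\lambda_n(D)<-1\}$. For $d=1,2,3$ respectively, $\beta^{-2}=a^{2-d/2}$ equals, up to $o(1)$,
\[
x^{3/2}-\tfrac34\;,\qquad x+\tfrac1{4\pi}\log x\;,\qquad\sqrt x+\tfrac1{8\pi}\;.
\]
Therefore
\begin{equation}\label{Eq:pbeta}
p_\beta:=K_d\,\beta^{1-d}e^{-\rho/\beta^2}\qquad\text{satisfies}\qquad a^{d/2}p_\beta\sim\nu(x)\;.
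\end{equation}
For $d=1$ we used that $Q=\sqrt2/\cosh$, $\rho=8/3$, $\sigma^2=64/15$ and $\theta_i=\frac2{(i+1)(i+2)}$. These give $\sum\theta_i=2$ and $\prod_{i\ge2}\frac{1-\theta_i}{1-3\theta_i}=5$, hence $K_1=e^{-2}/\pi$.

\section{Wells and the Laplace method}\label{Sec:Wells}

Limits are now taken as $\beta\downarrow0$. Let $r=(\log\beta)^2$, so that $e^{-cr}=O(\beta^\infty)$. Tori have side at least $r^2$. Fix a smooth radial function $\chi$ with $\un_{B(0,1/2)}\le\chi\le\un_{B(0,3/4)}$, and set
\[
\chi_z=\chi\Big(\frac{\cdot-z}r\Big)\;,\qquad q_z=\chi_zQ_z^2\;,\qquad q=q_0\;,\qquad X(z)=\langle\zeta,q_z\rangle\;.
\]
The field $X$ is smooth, stationary and Gaussian. The numbers $M_r=\|q\|^2$ and $\sigma_r=\|\partial_1q\|$ equal $M$ and $\sigma$ up to $O(\beta^\infty)$.

\begin{definition}
Given $\delta>0$, a point $z$ is a \emph{well} if $\beta X(z)\ge(1-\delta)M_r$ and $X(z)>X(z')$ whenever $0<|z'-z|\le3r$. Its \emph{energy} is $\Lambda(z)=\lambda_1(B(z,r))$.
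\end{definition}

Two wells are more than $3r$ apart. Whether $z$ is a well, and its energy, depend only on the noise in $B(z,4r)$.

\begin{proposition}\label{P:Laplace}
There is $\delta\in(0,1/10)$ such that, for every $s\in\R$, the expected number per unit volume of wells with energy less than $-1+s\beta^2$ is equivalent to $e^{s\|Q\|^2}p_\beta$.
\end{proposition}

By monotonicity, the same holds if $s$ depends on $\beta$ and converges. By locality, it suffices to prove the proposition for $\X=\R^d$.

\subsection{A second order expansion}

For $(g,f)$ close to $0$ in $L^\infty\times(L^2+L^\infty)$, write $w=1+g$ and define
\[
\mathfrak a(v)=\int w^2|\nabla v|^2+wv^2-fw^2v^2\;,\qquad\mu(g,f)=\sup_{v\in H^1(\R^d)}\frac{\int Q^2w^2v^2}{\mathfrak a(v)}\;.
\]
Let $\mu_r(g,f)$ be the same supremum over $H^1_0(B(0,r))$, with $q$ in place of $Q^2$.

\begin{lemma}\label{L:mu}
In a neighbourhood of $0$, the function $\mu$ is analytic and $0\le\mu-\mu_r\le Ce^{-cr}$. Moreover
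\begin{equation}\label{Eq:mu0}
M\mu(0,f)=M+\langle f,Q^2\rangle+\langle f,Af\rangle+O\big(\|f\|_{L^2+L^\infty}^3\big)\;.
\end{equation}
\end{lemma}
Note that $Tf=Q\,G*(Qf)$, and hence $Af$, make sense for bounded $f$.
\begin{proof}
The denominator and the numerator are given by bounded self-adjoint operators $\mathsf A$ and $\mathsf B$ on $H^1$, which are polynomial in $(g,f)$. Then $\mu$ is the top of the spectrum of $\mathsf A^{-1/2}\mathsf B\mathsf A^{-1/2}$. At $0$, $\mathsf A$ is the identity and $\mathsf B$ has the same non-zero spectrum as $T$. Since $\theta_0$ is simple and isolated, $\mu$ is analytic and is attained at some $v$.

Let $\psi(y)=e^{(|y|\wedge m)/4}$. Testing the equation of $v$ against $\psi^2v$ gives
\[
\tfrac12\|\psi v\|_{H^1}^2\le\mathfrak a(\psi v)=\mu^{-1}\!\int Q^2w^2\psi^2v^2+\int w^2|\nabla\psi|^2v^2\le C\|v\|^2+\tfrac18\|\psi v\|^2\;.
\]
Letting $m\to\infty$, we get $\|e^{|y|/4}v\|_{H^1}\le C\|v\|$. The test function $\chi_0v$ now shows that $\mu_r\ge\mu-Ce^{-cr}$. The bound $\mu_r\le\mu$ is clear.

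Finally, $\mu(0,f)$ is the top eigenvalue of $Q(1-\Delta-f)^{-1}Q=T+QGfGQ+QGfGfGQ+\dots$, and $GQe_0=Q/\sqrt M$. Second order perturbation theory gives the terms $\langle f,Q^2\rangle/M$ and $\big(\langle f,Tf\rangle+\langle Tf,STf\rangle\big)/M$.
\end{proof}

Let $R=100r$, and let $\zeta^R$ be the periodic extension of the noise from $(-R/2,R/2)^d$. Set $g_i=\langle\zeta,e_i\rangle$.

\begin{lemma}\label{L:Exp}
There are $c_0,C>0$ and a random variable $Y$, depending on $\beta$, with the following properties. Fix $s\in\R$ and let $\beta$ be small enough. If $\zeta$ is small on $(-R/2,R/2)^d$, with periodic landscape $w$, then for all $k\in L^2$ with $\beta\|k\|\le c_0$,
\begin{multline}\label{Eq:Exp}
\Big|\frac M{\beta^2}\big(\mu(w-1,\beta k+\beta^2s)-1\big)-\frac1\beta\langle\zeta^R+k,Q^2\rangle\\
-\Big(Y+2\langle A\zeta^R,k\rangle+\langle k,Ak\rangle+s\|Q\|^2\Big)\Big|\le C\big(\beta^{7/10}+\beta\|k\|^3\big)\;.
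\end{multline}
In probability, $Y\to\sum_{i\ge0}(\alpha_ig_i^2-\theta_i)$, and $A\zeta^R\to\sum_{i\ge0}\alpha_ig_ie_i$ in $L^2$.
\end{lemma}
\begin{proof}
Let $\mu_1$ and $\mu_2$ be the linear and quadratic terms of $\mu$ at $0$. By \eqref{Eq:Small},
\[
\mu(w-1,\beta k+\beta^2s)=1+\beta\mu_1(w_1,k)+\beta^2\big(\mu_1(w_2,s)+\mu_2(w_1,k)\big)+O\big(\beta^{27/10}+\beta^3\|k\|^3\big)\;.
\]
We identify the coefficients by undoing the conjugation at fixed $\eps$. For a small parameter $b$, let $\tilde w=1+bw_{1,\eps}+b^2w_{2,\eps}$. By \eqref{Eq:Rec},
\[
\tilde V:=\frac{(1-\Delta)\tilde w-1}{\tilde w}=b\zeta^R_\eps-b^2c_\eps+O(b^3)\qquad\text{in }L^\infty\;.
\]
The substitution $u=\tilde wv$ shows that $\mu(\tilde w-1,f)=\mu(0,f+\tilde V)$. Take $f=bk+b^2s$ and compare the powers of $b$, using \eqref{Eq:mu0}:
\begin{align*}
M\mu_1(w_{1,\eps},k)&=\langle\zeta^R_\eps+k,Q^2\rangle\;,\\
M\mu_1(w_{2,\eps},s)+M\mu_2(w_{1,\eps},k)&=Y_\eps+2\langle A\zeta^R_\eps,k\rangle+\langle k,Ak\rangle+s\|Q\|^2\;,
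\end{align*}
where $Y_\eps=\langle\zeta^R_\eps,A\zeta^R_\eps\rangle-c_\eps\|Q\|^2$. The left-hand sides converge as $\eps\downarrow0$. Also $A\zeta_\eps^R\to A\zeta^R$ in $L^2$, since $\zeta^R=(1-\Delta)w_1$ lies in $H^{-2}$ of the torus. So $Y=\lim Y_\eps$ exists and \eqref{Eq:Exp} holds.

Write $\zeta^R=J\zeta$. By (Q1), the operator $Q^{1/2}(J-1)$ has norm $O(e^{-cR})$ on $L^2$. The operator $Q^{1/2}GQ^{1/2}$ is Hilbert--Schmidt. Hence $AJ$ and $J^*AJ$ converge to $A$ in Hilbert--Schmidt norm, and $J^*TSTJ\to TST$ in trace norm. This gives the limit of $A\zeta^R$. It also shows that $Y_\eps-\E Y_\eps$, which lies in the second Wiener chaos, tends to $\sum\alpha_i(g_i^2-1)$ as $\eps\downarrow0$ and then $R\to\infty$.

In the same limit, the contribution of $TST$ to $\E Y_\eps$ tends to $\mathrm{Tr}(TST)=\sum(\alpha_i-\theta_i)$. The rest of $\E Y_\eps$ equals
\[
\int G(y)\big(Q*Q(y)-Q*Q(0)\big)\varrho_\eps^{*2}(y)\,dy+\sum_{m\in\mathbb Z^d\setminus\{0\}}\int G(y)\,Q*Q(y)\,\varrho_\eps^{*2}(y-Rm)\,dy\;,
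\]
where $\varrho_\eps^{*2}=\varrho_\eps*\varrho_\eps$. The first term is $O(\eps)$ because $Q*Q$ is smooth and even. The second one is $O(e^{-cR})$.
\end{proof}

\subsection{The intensity of the wells}

\begin{proof}[Proof of Proposition~\ref{P:Laplace}]
\textit{Kac--Rice formula.} Let $\Psi$ be a bounded Borel functional of the noise. The expected sum of $\Psi(\zeta(z+\cdot))$ over the critical points $z$ of $X$ in a unit cube equals
\[
(2\pi\sigma_r^2)^{-d/2}\,\E\big[\,|\det\nabla^2X(0)|\,\Psi(\zeta)\ \big|\ \nabla X(0)=0\big]\;.
\]
For continuous cylindrical $\Psi$ this is~\cite[Th.~6.4 and Prop.~6.5]{AW}. It extends to Borel $\Psi$ because both sides are finite measures. To make $\Lambda(0)$ a Borel functional defined for every realisation, we take the upper limit of the regularised eigenvalues.

The functions $q,\partial_1q,\dots,\partial_dq$ are orthogonal. Let $\Pi$ be the orthogonal projection on their span, and set $\eta=\zeta-\Pi\zeta$. Given $\nabla X(0)=0$, the noise has the law of $\eta+tq/\beta$, where $t$ is an independent centred Gaussian variable of variance $\beta^2/M_r$. For this noise,
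\[
\beta X(0)=tM_r\;,\qquad\nabla^2X(0)=-\frac{t\sigma_r^2}\beta\,\mathrm{Id}+\Theta\;,\qquad\Theta=\langle\eta,\nabla^2q\rangle\;.
\]
By Lemma~\ref{L:Form}, $\Lambda(0)$ is non-increasing in $t$. Let $t_*$ be the infimum of those $t\ge1-\delta$ for which $\Lambda(0)<-1+s\beta^2$. It is a function of $\zeta$, and we set
\[
F_\beta(\zeta)=\frac{M_r(1-t_*^2)}{2\beta^2}\le\frac{M\delta}{\beta^2}\;.
\]
After the change of variable $u=M_r(1-t^2)/(2\beta^2)$, the intensity that we seek is
\begin{equation}\label{Eq:KR}
\frac{\sigma_r^d\,\beta^{1-d}e^{-M_r/(2\beta^2)}}{(2\pi)^{(d+1)/2}\sqrt{M_r}}\;\E\int_{-\infty}^{F_\beta}\big|\det\big(t\,\mathrm{Id}-\beta\sigma_r^{-2}\Theta\big)\big|\,\un_{W_t}\,\frac{e^u}t\,du\;.
\end{equation}
Here $W_t$ is the event that $z\mapsto t\langle q,q_z\rangle+\beta\langle\eta,q_z\rangle$ has a strict maximum over $\bar B(0,3r)$ at $0$.

We have $\langle q,q_z\rangle\le M_r-c(|z|^2\wedge1)$. The field $\langle\eta,q_z\rangle$ vanishes at $0$ together with its gradient. With probability tending to $1$, its $\mathcal C^2$-norm on $B(0,3r)$ is at most $\beta^{-1/2}$. In that case $W_t$ holds for all $t\ge1-\delta$.

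\smallskip
\textit{Exponential moments of $F_\beta$.} Let $\cG$ be the set of realisations that are small on $(-R/2,R/2)^d$ and satisfy
\[
|Y|+\|A\zeta^R\|+\|\Pi\zeta\|\le K\;,\qquad|\langle\zeta^R,Q^2-q\rangle|\le\beta^2\;.
\]
By Lemma~\ref{L:Exp}, $\liminf_\beta\P(\cG)$ tends to $1$ as $K\to\infty$. Fix $K$ such that $\P(\cG)\ge1/2$ for small $\beta$. Take $\zeta\in\cG$ and $k'\in L^2$ with $\beta\|k'\|\le c_0/2$. Then $(1-\Pi)(\zeta+k')=\zeta+k$, where
\[
k=(1-\Pi)k'-\Pi\zeta\;.
\]
Apply Lemma~\ref{L:Form} with $h=\beta k+tq$ and $V=1/w-1$. It gives
\begin{equation}\label{Eq:tstar}
t_*(\zeta+k')=\frac1{\mu_r(w-1,\beta k+\beta^2s)}\vee(1-\delta)\;.
\end{equation}
Since $\langle\zeta^R+k,q\rangle=0$, the first order term in \eqref{Eq:Exp} is
\begin{equation}\label{Eq:First}
\beta^{-1}\langle\zeta^R+k,Q^2-q\rangle=O\big(\beta(1+\|k\|)\big)\;.
\end{equation}
Now $\Pi$ converges in norm to the projection on the span of $e_0,\dots,e_d$, so the norm of $(1-\Pi)A(1-\Pi)$ tends to $\alpha_{d+1}$. Using $1-\mu^{-2}\le2(\mu-1)$ and $\mu_r\le\mu$, we deduce from \eqref{Eq:Exp} that
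\[
F_\beta(\zeta+k')\le\big(\alpha_{d+1}+o(1)+C\beta\|k'\|\big)\|k'\|^2+C_{K,s}(1+\|k'\|)\;,
\]
where $C$ depends only on $d$. By \eqref{Eq:Gap} we can pick $\alpha\in(\alpha_{d+1},1/2)$. There is then $c_1>0$, depending only on $d$, such that
\begin{equation}\label{Eq:Quad}
F_\beta(\zeta+k')\le\alpha\|k'\|^2+C'_{K,s}
\end{equation}
whenever $\beta\|k'\|\le c_1$. We now fix $\delta<1/10$ with $M\delta\le\alpha c_1^2$. Since $F_\beta\le M\delta/\beta^2$, the bound \eqref{Eq:Quad} holds for \emph{all} $k'\in L^2$. By \eqref{Eq:Borell}, $\P(F_\beta>\alpha u^2+C'_{K,s})\le e^{-u^2/2}$. As $\alpha<1/2$, the variables $e^{F_\beta}$ are bounded in $L^p$ for some $p>1$.

\smallskip
\textit{The limit.} Take $k'=0$, so that $k=-\Pi\zeta\to-\sum_{i\le d}g_ie_i$. By \eqref{Eq:tstar}, \eqref{Eq:First} and Lemmas~\ref{L:mu} and~\ref{L:Exp}, $F_\beta$ converges in probability to
\[
F=\sum_{i>d}(\alpha_ig_i^2-\theta_i)-1-\frac d3+s\|Q\|^2\;.
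\]
In \eqref{Eq:KR} we have $1-\delta\le t\le1+u_-$, and $t\to1$ for fixed $u$. The integral thus converges in probability to $e^F$. It is bounded by $C(1+|\Theta|)^d(1+e^{F_\beta})$, which is uniformly integrable because $\Theta$ is Gaussian with bounded variance. The expectation therefore tends to
\[
\E e^F=e^{s\|Q\|^2-1-d/3}\prod_{i>d}(1-2\alpha_i)^{-1/2}e^{-\theta_i}\;.
\]
It remains to note that $1-2\alpha_i=(1-3\theta_i)/(1-\theta_i)$.
\end{proof}

\subsection{From wells to eigenvalues}

The parameter $\delta$ is now fixed. Let $\cG_y$ be the set of realisations that are small on the cube of side $100r$ centred at $y$, and whose $H^{-2}(B(y,30r))$-norm is at most $\beta^{-1/2}$. Then $\P(\cG_y)\to1$. Given $\gamma>0$, say that $y$ is \emph{tame} if
\[
\zeta=\zeta_0+h/\beta\qquad\text{with }\zeta_0\in\cG_y\text{ and }\|h\|^2\le M+\gamma\;.
\]
By \eqref{Eq:Borell},
\begin{equation}\label{Eq:Tame}
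\P(y\text{ is not tame})\le e^{-(M+\gamma)/(2\beta^2)}\le p_\beta\,e^{-c/\beta^2}\;.
\end{equation}
Suppose that $y$ is tame, and let $w$ be the landscape of $\zeta_0$. By Lemma~\ref{L:Form} and \eqref{Eq:Small}, every $u=wv\in\cV(B(y,30r))$ satisfies
\begin{equation}\label{Eq:Local}
\cE(u)+\|u\|^2=(1+o(1))\|v\|_{H^1}^2-\int hv^2\;,\qquad\|v\|_{H^1}^2\le C\big(\cE(u)+C\|u\|^2\big)\;.
\end{equation}
Moreover
\begin{equation}\label{Eq:XLocal}
\beta X(z)=\langle h,q_z\rangle+o(1)\qquad\text{in }\mathcal C^2(B(y,25r))\;.
\end{equation}
These estimates are deterministic and uniform.

\begin{lemma}\label{L:Tame}
For every $\tau>0$ there is $\gamma>0$ such that the following holds when $\beta$ is small enough and $y$ is tame.
\begin{enumerate}
\item The ball $B(y,20r)$ contains at most one well.
\item If $u\in\cV(B(y,10r))$, $\|u\|=1$ and $\cE(u)\le-1+\gamma$, then $B(y,20r)$ contains a well $z$, and for some sign
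\begin{equation}\label{Eq:Shape}
\|u\pm\phi_z\|\le\tau\;,\qquad\|\beta\zeta-Q_z^2\|_{H^{-2}(B(z,r))}\le\tau\;.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
If $z,z'$ are two wells in the ball, then $q_z$ and $q_{z'}$ have disjoint supports. So \eqref{Eq:XLocal} gives $2(1-\delta)M-o(1)\le\sqrt{2M(M+\gamma)}$, which is false for $\gamma\le M/2$.

For item 2, restrict $h$ to $B(y,30r)$ and let $\tau'$ be small compared with $\tau$ and $\delta$. By \eqref{Eq:Local}, Lemma~\ref{L:Stab} applies if $\gamma$ is small. It provides $z_0$ such that $h$ and $\pm u$ are within $2\tau'$ of $Q_{z_0}^2$ and $\phi_{z_0}$. As $u$ vanishes outside $B(y,10r)$, we have $|z_0-y|\le10r+1$. By \eqref{Eq:XLocal}, $\beta X$ is within $O(\tau')$ of $(Q^2*Q^2)(\cdot-z_0)$ in $\mathcal C^2(B(y,25r))$. The function $Q^2*Q^2$ vanishes at infinity and has a unique maximum, at $0$, with value $M$ and Hessian $-\sigma^2\mathrm{Id}$. Hence $X$ has a unique maximum $z$ on $B(y,25r)$, with $|z-z_0|=O(\tau')$ and $\beta X(z)\ge M-O(\tau')$. This point is a well, and it satisfies \eqref{Eq:Shape}.
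\end{proof}

Fix $\tau<\|\phi_0\|_{L^2(B(0,1))}$ and the corresponding $\gamma$. Constants may depend on $\gamma$ from now on. Divide $\X$ into cubic \emph{cells} of side between $1/2$ and $1$. A bounded open set $U$ is \emph{tame} if all the centres of cells within distance $3r$ of $U$ are tame.

Let $\cZ_U$ be the set of wells $z$ such that $U_z=U\cap B(z,r)$ is non-empty. List them as $z_1,z_2,\dots$ in such a way that $\Lambda_i=\lambda_1(U_{z_i})$ is non-decreasing. The sets $U_z$ are disjoint, so $\lambda_n(U)\le\Lambda_n$ whenever $z_n$ exists.

\begin{proposition}\label{P:Red}
Fix $n$ and let $\beta$ be small enough. Assume that $U$ is tame and that $\lambda_n(U)\le-1+\gamma/2$.
\begin{enumerate}
\item The well $z_n$ exists, and $\lambda_n(U)\ge\Lambda_n-\beta^4$.
\item If moreover $|\Lambda_i-\Lambda_n|\ge\beta^3$ for all $i\ne n$, then the $n$-th normalised eigenfunction $\varphi$ satisfies $|\varphi(y)|\le Ce^{-c|y-z_n|}$. Furthermore \eqref{Eq:Shape} holds for $z=z_n$ and $u=\chi_{z_n}\varphi/\|\chi_{z_n}\varphi\|$.
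\end{enumerate}
The constants $c,C$ do not depend on $n$, $U$ or $\beta$.
\end{proposition}
\begin{proof}
We first draw three consequences of tameness. Use the IMS formula with functions $f_i$ supported in balls of radius $3r$ around centres of cells, and such that $\sum|\nabla f_i|^2\le C/r^2$.
\begin{itemize}
\item By \eqref{Eq:Local}, $\lambda_1(U)\ge-C$.
\item If $u\in\cV(U)$ vanishes on $B(z,1)$ for all $z\in\cZ_U$, then no multiple of $f_iu$ satisfies \eqref{Eq:Shape}. Hence $\cE(u)\ge(-1+\gamma-C/r^2)\|u\|^2$.
\item For $z\in\cZ_U$ we have $\lambda_2(U_z)>-1+\gamma$. Otherwise some $u$ orthogonal to $\phi_z$ would satisfy \eqref{Eq:Shape}.
\end{itemize}

\textit{Agmon estimate.} Let $\sd=\mathrm{dist}(\cdot,\cZ_U)\wedge r$ and $b=\sqrt\gamma/4$. Let $\varphi$ be a normalised eigenfunction with eigenvalue $\lambda\le-1+\gamma/2$, and let $F$ be a function with $|\nabla F|\le b$. Apply \eqref{Eq:IMS} with $f=((\sd-1)_+\wedge1)\,e^{F+b\sd}$. We get
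\[
(-1+\gamma-C/r^2)\|f\varphi\|^2\le\cE(f\varphi)\le(\lambda+4b^2)\|f\varphi\|^2+C\|e^F\varphi\un_{\sd\le2}\|^2\;.
\]
Since $\lambda+4b^2\le-1+3\gamma/4$, this yields
\begin{equation}\label{Eq:Agmon}
\|e^{F+b\sd}\varphi\|\le C\|e^F\varphi\un_{\sd\le2}\|\;.
\end{equation}

\textit{Eigenvalues.} Let $u$ be a unit vector in the span of the first $n$ eigenfunctions, and let $\bar\chi=\sum_{z\in\cZ_U}\chi_z$. Taking $F=0$ in \eqref{Eq:Agmon} gives $\|u\un_{\sd\ge r/2}\|=O(\beta^\infty)$. As $\|H(U)u\|\le C$, we obtain $\|\bar\chi u\|=1-O(\beta^\infty)$ and
\[
\cE(\bar\chi u)=\langle H(U)u,\bar\chi^2u\rangle+\|u\nabla\bar\chi\|^2\le\lambda_n(U)+O(\beta^\infty)\;.
\]
By the min-max formula, $\lambda_n(\bigcup_zU_z)\le\lambda_n(U)+\beta^4<-1+\gamma$. Below $-1+\gamma$, the spectrum of $H(\bigcup_zU_z)$ consists only of the $\Lambda_i$. This proves item 1.

\smallskip
\textit{Eigenfunctions.} Let $\lambda=\lambda_n(U)$ and $z\in\cZ_U\setminus\{z_n\}$. The spectrum of $H(U_z)$ is at distance at least $\beta^3/2$ from $\lambda$. Put $\psi=(H(U_z)-\lambda)^{-1}\chi_z\varphi$. Write $\varphi=wv$ and $\psi=wv'$ near $z$, with the landscape $w$ of a neighbouring tame point. By \eqref{Eq:Local}, $\|v'\|_{H^1}\le C\beta^{-3}\|\chi_z\varphi\|$. Moreover
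\[
\|\chi_z\varphi\|^2=\cE(\chi_z\varphi,\psi)-\cE(\varphi,\chi_z\psi)=\int w^2\,\nabla\chi_z\cdot(v\nabla v'-v'\nabla v)\;.
\]
Let $f$ be a cutoff equal to $1$ on the support of $\nabla\chi_z$ and supported in $\mathsf C_z=B(z,r)\setminus B(z,r/3)$. By \eqref{Eq:IMS} and \eqref{Eq:Local}, $\|fv\|_{H^1}\le C\|\varphi\|_{L^2(\mathsf C_z)}$. Therefore
\begin{equation}\label{Eq:Res}
\|\chi_z\varphi\|\le C\beta^{-3}\|\varphi\|_{L^2(\mathsf C_z)}\le C\beta^{-3}e^{-br/3}\|e^{b\sd}\varphi\|_{L^2(B(z,r))}\;.
\end{equation}
By Lemma~\ref{L:Tame}, the points of $\cZ_U$ are at least $10r$ apart. We can thus flatten a small multiple of $|\cdot-z_n|$ into a function $F$ that is constant on each $B(z,r)$ with $z\ne z_n$, and satisfies $|\nabla F|\le b$, $F(z_n)=0$ and $F\ge c|\cdot-z_n|$. By \eqref{Eq:Res}, the contribution of the wells $z\neq z_n$ to the right-hand side of \eqref{Eq:Agmon} is absorbed by the left-hand side. Hence $\|e^F\varphi\|\le C$, and \eqref{Eq:DG} gives the pointwise bound. Finally, by \eqref{Eq:IMS}, the Rayleigh quotient of $\chi_{z_n}\varphi$ is $\lambda+o(1)$, so Lemma~\ref{L:Tame} applies.
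\end{proof}

\section{The Anderson hamiltonian}\label{Sec:Anderson}

\subsection{Counting the wells}

Let $D$ be a cube or a torus of side at least $r^2$, and set $m=|D|p_\beta$. Let $D^\pm$ be the cube $D$ enlarged or shrunk by $r$ in every direction; for the torus, $D^\pm=D$. By \eqref{Eq:Tame},
\begin{equation}\label{Eq:DTame}
\P(D\text{ is not tame})\le m\,e^{-c/\beta^2}\;.
\end{equation}
Let $\cP$ be the point process of the pairs $\big(z,\beta^{-2}(\Lambda(z)+1)\big)$, where $z$ ranges over the wells.

\begin{lemma}\label{L:Stein}
Fix $s\in\R$. For small $\beta$ and every Borel set $B\subset D^+\times(-\infty,s)$, the total variation distance between $\cP(B)$ and a Poisson variable with the same mean is at most $m\,e^{-c/\beta^2}$.
\end{lemma}
\begin{proof}
Each cell $i$ contains at most one well. So $\cP(B)$ is a sum of indicators $I_i$, with $\E I_i\le Cp_\beta$. Write $i\sim j$ if the two cells are within distance $10r$. Then $I_i$ is independent of $(I_j)_{j\not\sim i}$. By the Chen--Stein bound~\cite[Th.~1]{AGG}, the distance is at most
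\[
2\sum_{i\sim j}\E I_i\,\E I_j+2\sum_{i\sim j,\,i\ne j}\E[I_iI_j]\;.
\]
If $I_iI_j=1$ in the second sum, then the centre of $i$ is not tame, by Lemma~\ref{L:Tame}. We conclude by \eqref{Eq:Tame}.
\end{proof}

Fix $n$, and let $s\to0$ together with $\beta$. Since $\Lambda(z)\le\lambda_1(D_z)$, with equality for $z\in D^-$, Proposition~\ref{P:Red} gives
\begin{equation}\label{Eq:Sandwich}
\begin{split}
\cP\big(D^-\times(-\infty,s)\big)\ge n\quad&\Longrightarrow\quad\lambda_n(D)<-1+s\beta^2\;,\\
D\text{ tame and }\lambda_n(D)<-1+s\beta^2\quad&\Longrightarrow\quad\cP\big(D^+\times(-\infty,s+\beta^2)\big)\ge n\;.
\end{split}
\end{equation}
Both counts have mean $(1+o(1))m$, by Proposition~\ref{P:Laplace}. Consequently, as long as $m$ stays bounded,
\begin{equation}\label{Eq:Count}
\P\big(\lambda_n(D)<-1+s\beta^2\big)=(1+o(1))\,\pi_n(m)+O\big(m\,e^{-c/\beta^2}\big)\;.
\end{equation}

\subsection{Tail estimates}

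\begin{proof}[Proof of Theorem~\ref{Th:Tail}, item 1]
Take $D$ as in Subsection~\ref{Sub:Scaling}, so that $m\sim(2L)^d\nu(x)$ by \eqref{Eq:pbeta}. We must show that $\P(\lambda_n(D)<-1)\sim\pi_n(m)$. Passing to a subsequence, we may assume that $m$ has a limit in $[0,\infty]$.

If the limit is finite and positive, or if it is $0$ and $n=1$, the claim is \eqref{Eq:Count}. If it is infinite, apply \eqref{Eq:Count} to a sub-cube of volume $K/p_\beta$ and let $K\to\infty$: both sides tend to $1$. It remains to treat $n=2$ with $m\to0$, where the error term in \eqref{Eq:Count} is too large. Fix an integer $\ell\ge2$, and split $D$ into $K=\ell^d$ equal cubes $D_1,\dots,D_K$.

\smallskip
\textit{Lower bound.} The events $\{\lambda_1(D_j^-)<-1\}$ are independent, and each has probability $(1+o(1))m/K$. If two of them occur, then $\lambda_2(D)<-1$. Hence $\P(\lambda_2(D)<-1)\ge(1-o(1))\binom K2m^2/K^2$.

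\smallskip
\textit{Upper bound.} Let $D_j^{++}$ be $D_j$ enlarged by $2r$. For an open set $U\subset D$, define
\[
A_j(U)=\{\lambda_1(U\cap D_j^{++})<-1+\beta^3\}\;,\qquad A_0(U)=\{\lambda_1(U)<-1\}\setminus\bigcup_{j=1}^KA_j(U)\;.
\]
Cut $D$ into $2^{ld}$ equal tiles. Call $U$ admissible if it is the interior of a union of tiles and $\bar U\subset D$. Let $A_j^l$ be the union of the $A_j(U)$ over all admissible $U$. By Proposition~\ref{P:Red}, no $A_0(U)$ occurs when $D$ is tame. So \eqref{Eq:DTame} and \eqref{Eq:Count} give, uniformly in $l$,
\[
\P(A_0^l)=o(m)\;,\qquad\P(A_j^l)\le\P\big(\lambda_1(D_j^{++})<-1+\beta^3\big)=(1+o(1))\,m/K\quad(j\ge1)\;.
\]

Suppose that $\lambda_2(D)<-1$. The first two eigenfunctions are continuous in $D$. If one of them changes sign, take its positive and negative parts. Otherwise take their absolute values, whose product vanishes by orthogonality. In both cases we obtain continuous functions $wv_1,wv_2\ge0$ in $\cV(D)$, with $v_1v_2=0$ and Rayleigh quotients less than $-1$. Replace $v_i$ by $(v_i\wedge\psi_i-t)_+$, where $\psi_i\in\mathcal C_c^\infty(D)$ is close to $v_i$ in $H^1$ and $t>0$ is small. The quotients remain less than $-1$, and the supports are now compact and disjoint. For all large $l$ there are therefore admissible sets $U,U'$ such that $\lambda_1(U)<-1$, $\lambda_1(U')<-1$, and no tile meets both $\bar U$ and $\bar U'$.

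The noises in the different tiles are independent and take values in standard Borel spaces. Up to a null set, $A_j(U)$ is determined by the tiles that meet $\bar U$. Thus, for some $0\le i\le j\le K$, the events $A^l_i$ and $A^l_j$ occur disjointly, that is, they are guaranteed by disjoint sets of coordinates. The van den Berg--Kesten--Reimer inequality, in the version of~\cite{AGH} for Borel sets in a finite product, bounds the probability of this by $\P(A_i^l)\P(A_j^l)$. By Fatou's lemma,
\[
\P(\lambda_2(D)<-1)\le\liminf_{l\to\infty}\sum_{0\le i\le j\le K}\P(A_i^l)\P(A_j^l)\le(1+o(1))\binom{K+1}2\frac{m^2}{K^2}\;.
\]
Letting $K\to\infty$ in the two bounds gives $\P(\lambda_2(D)<-1)\sim m^2/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Tail}, item 2]
At fixed $\eps$, minus the first eigenvalue is a convex function of $\xi$. By Ehrhard's inequality~\cite{Ehr}, its distribution function has the form $\Phi\circ g$, where $\Phi$ is the Gaussian distribution function and $g$ is concave. It is therefore concave where it exceeds $1/2$. This property passes to the limit, so $P(x)=\P(\lambda_{1,L}<-x)$ is convex for large $x$. Let $b=\|Q\|^2x^{1-d/2}$. By item 1 and (Q1), $P(x+u/b)/P(x)\to e^{-u}$ for all $u\in\R$. Convergence of convex functions implies that of their one-sided derivatives at $u=0$. Hence $-P'(x)\sim bP(x)$.
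\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Rate}]
Let $V$ be as in the definition of $\rho_n$. The Birman--Schwinger principle gives $n\le\|V_+^{1/2}GV_+^{1/2}\|_{\rm HS}^2\le\|G\|^2\|V\|^2$. The bound $\rho_n\le n\rho$ is obtained by placing $n$ potentials close to $Q^2$ far apart. The values of $\rho_1$ and $\rho_2$ will follow from the asymptotics and Theorem~\ref{Th:Tail}.

\smallskip
\textit{Upper bound.} Let $D$ be a cube of side between $r^2$ and $\beta^{-5}$. Suppose that $\zeta=\zeta_0+h/\beta$, where $\zeta_0$ is small on the cube twice as large, and that $\lambda_n(D)<-1+\beta$. By \eqref{Eq:Form} and \eqref{Eq:Small}, there is an $n$-dimensional subspace of $H^1_0(D)$ on which
\begin{equation}\label{Eq:Sub}
\int h_+v^2\ge(1-C\beta^{9/10})\|v\|_{H^1}^2\;.
\end{equation}
By the min-max formula, $\|h\|^2\ge(1-C\beta^{9/10})^2\,2\rho_n$. Then \eqref{Eq:Borell} gives
\begin{equation}\label{Eq:Upper}
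\P(\lambda_n(D)<-1+\beta)\le\exp\big(-(1-o(1))\rho_n/\beta^2\big)\;,\qquad\text{uniformly in }n\;.
\end{equation}

If $D$ is a torus of side $\ell$ and $n$ is fixed, we obtain \eqref{Eq:Sub} on the torus, and we may assume that $\|h\|^2\le2\rho_n$. By averaging over translations, there is a fundamental cube such that $h$ has $L^2$-norm $o(1)$ within distance $\sqrt\ell$ of its boundary. Let $f$ be a cutoff supported in the open cube, equal to $1$ outside this collar, with $\|\nabla f\|_\infty=o(1)$. Then $\int h_+(fv)^2\ge(1-o(1))\|v\|^2_{H^1}\ge(1-o(1))\|fv\|_{H^1}^2$. In particular $v\mapsto fv$ is injective on our subspace, and we conclude as before.

\smallskip
\textit{Lower bound.} Given $\kappa>0$, pick a compactly supported $h\ge0$ with $\|h\|^2\le2\rho_n+\kappa$, and an $n$-dimensional subspace of $\mathcal C_c^\infty$ on which $\int hv^2\ge(1+\kappa')\|v\|^2_{H^1}$ for some $\kappa'>0$. Let $\cG$ be the set of realisations that are small on the cube of side $100r$ centred at $0$. If $\zeta-h/\beta\in\cG$ and $\beta$ is small, then $\lambda_n(D)<-1$. By the Cameron--Martin formula, this event has probability
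\[
e^{-\|h\|^2/(2\beta^2)}\,\E\big[\un_\cG\,e^{-\langle\zeta,h\rangle/\beta}\big]\ge\big(\P(\cG)-\tfrac12\big)\,e^{-\|h\|^2/(2\beta^2)}\;.
\]
Since $\beta^{-2}\sim x^{2-d/2}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th:Tail}, item 3]
As $N$ is monotone and $\nu$ is continuous, we may assume that $N$ is continuous at $-x$. Let $\mathcal N(U,E)=\#\{n:\lambda_n(U)<E\}$. Let $D$ and $D'$ be cubes of sides $\beta^{-3}$ and $\beta^{-3}+2\beta^{-2}$, and tile $\R^d$ by translates of $D$.

Dirichlet bracketing bounds the number of eigenvalues in a large box from below by a sum over the tiles. For an upper bound, use the IMS formula with functions supported in the corresponding translates of $D'$, and such that $\sum|\nabla f_i|^2\le C\beta^4$. By \eqref{Eq:Scale} and the law of large numbers,
\[
\frac{\E\,\mathcal N(D,-1)}{|D|}\le a^{-d/2}N(-x)\le\frac{\E\,\mathcal N(D',-1+\beta^3)}{|D|}\;.
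\]
The left-hand side is at least $(1-o(1))p_\beta$, by \eqref{Eq:Sandwich}. For fixed $n_0$, \eqref{Eq:Sandwich} bounds $\E\,\mathcal N(D',-1+\beta^3)$ by
\[
(1+o(1))|D'|p_\beta+n_0\,\P(D'\text{ is not tame})+\sum_{n>n_0}\P\big(\lambda_n(D')<-1+\beta^3\big)\;.
\]
The second term is negligible by \eqref{Eq:DTame}. If $n_0$ is large, so is the third, by \eqref{Eq:Upper} and the bound $\rho_n\ge cn$. Hence $N(-x)\sim a^{d/2}p_\beta\sim\nu(x)$.
\end{proof}

\subsection{Poisson statistics and localisation}

\begin{proof}[Proof of Theorem~\ref{Th:Poisson}]
Apply Subsection~\ref{Sub:Scaling} with $x=x_L$. Then $m\to1$, $a/x_L\to1$, and
\begin{equation}\label{Eq:Conv}
\lambda_{n,L}+x_L=a^{d/2-1}\,\beta^{-2}(\lambda_n(D)+1)\;.
\end{equation}
Consider the image of $\cP$ under $(z,s)\mapsto(z/(L\sqrt a),\|Q\|^2s)$. Take a finite union of rectangles in $[-1,1]^d\times\R$, bounded from above in the last variable. By stationarity and Proposition~\ref{P:Laplace}, the mean number of points in this set converges to its mass under $2^{-d}dy\otimes e^udu$. By Lemma~\ref{L:Stein}, this number is asymptotically Poisson. Kallenberg's criterion~\cite{Kal}, which requires the convergence of the means and of the void probabilities, shows that the point process converges to the Poisson process of the statement. Since the rectangles may be unbounded from below, the lowest $n+1$ points converge jointly in law.

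For each fixed $s$, the expected number of wells in $D^+\setminus D^-$ with energy less than $-1+s\beta^2$ tends to $0$. With probability tending to $1$, the following therefore holds:
\begin{itemize}
\item $D$ is tame;
\item the wells $z_1,\dots,z_{n+1}$ lie in $D^-$ and are the wells of lowest energy in $D^+$;
\item their energies are less than $-1+\gamma/2$, and are at least $\beta^3$ apart.
\end{itemize}
Proposition~\ref{P:Red} then gives $\lambda_n(D)=\Lambda(z_n)+O(\beta^4)$, together with $|\varphi(y)|\le Ce^{-c|y-z_n|}$ for the $n$-th eigenfunction of $H(D)$.

The wells do not depend on $\tau$, and $\tau$ can be taken arbitrarily small. Hence, in probability, $|\varphi|(z_n+\cdot)\to\phi_0$ in $L^2_{\rm loc}$, and $\beta\zeta(z_n+\cdot)\to Q^2$ in $H^{-2}_{\rm loc}$. Near $z_n$, the function $\varphi/w$ satisfies a uniform H\"older bound, and $w\to1$ uniformly. The first convergence is thus locally uniform. With the exponential bound and (Q1), it forces every maximum of $|\varphi|$ to lie within $o(1)$ of $z_n$. All three items follow by undoing the scaling, using \eqref{Eq:Conv} and $\beta\zeta=-a^{-1}\xi(\cdot/\sqrt a)$.
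\end{proof}

\subsection{The bound on the landscape}\label{Sub:Models}

\begin{proof}[Proof of Proposition~\ref{P:Series}]
In dimension $1$, $c_\eps\to1/2$ and $\zeta_\eps\to\zeta$ in $\mathcal C^{-2/3}$. The $p$-th moment of the norm of $\zeta$ is $O(R)$. Multiplication is continuous from $\mathcal C^{3/4}\times\mathcal C^{-2/3}$ to $\mathcal C^{-2/3}$, and convolution with $G$ maps $\mathcal C^{-2/3}$ to $\mathcal C^{3/4}$, uniformly in $R$. The claim follows by induction on $n$.

Let $d\in\{2,3\}$. We use the regularity structure of the parabolic Anderson model, as described in~\cite[Sec.~2.2]{Lab}, with $|\Xi|=-d/2-\kappa$ for a small $\kappa>0$. Write $G=P_++P_-$, where $P_+$ is even, compactly supported and annihilates polynomials of low degree, and $P_-$ is smooth and exponentially decaying. Set $\tau_0=\un$ and $\tau_{i+1}=\cI(\tau_i\Xi)$. Let $\mathcal U$ be the span of those symbols among $\tau_i$, $X_j$ and $\cI(X_j\Xi)$ whose homogeneity is less than $7/4$. We rely on the following known facts.
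\begin{enumerate}
\item The renormalised models $Z_\eps=(\Pi^\eps,\Gamma^\eps)$ built on $\zeta_\eps$ and $P_+$ converge in probability to a model $Z$. The norm of $Z$ on a unit cube has moments of all orders. See~\cite{Hai,HP,HaL} and~\cite[Sec.~4.1 and 4.5]{Lab}.
\item For a basis symbol $\tau$ of $\mathcal U$, the value $(\Pi^\eps_y\,\tau\Xi)(y)$ is $\zeta_\eps(y)$ if $\tau=\tau_0$, $-\int P_+\varrho_\eps^{*2}$ if $\tau=\tau_1$, $-\tilde c_\eps$ if $\tau=\tau_3$, and $0$ otherwise; see~\cite[Sec.~4.1 and 4.2]{Lab}. For these smooth models, reconstruction is given by $\mathcal Rf(y)=(\Pi^\eps_yf(y))(y)$~\cite[Rem.~3.15]{Hai}.
\item There is a linear operator $\cK$ on periodic modelled distributions such that $\cK f-\cI f$ takes values in the polynomials and $\mathcal R\cK f=G*\mathcal Rf$. The maps $f\mapsto\cK(f\Xi)$ and $f\mapsto\cK f$ act on the space $\mathcal D^{7/4}$ of $\mathcal U$-valued modelled distributions with H\"older-type norm. They are jointly continuous in $f$ and the model. Their norms are bounded by a polynomial in the norm of the model, uniformly in $R$. See~\cite[Th.~3.10 and 5.12]{Hai} and~\cite[Sec.~3.2]{Lab}.
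\end{enumerate}
The model is a stationary and local function of the noise. By the first fact, its norm $\|Z\|$ on the torus therefore satisfies $\E\|Z\|^p\le C_pR^d$.

Let $b_\eps=\int P_-\varrho_\eps^{*2}$, which converges as $\eps\downarrow0$. Define $W_{-1}=0$, $W_0=\un$ and
\[
W_n=\cK(W_{n-1}\Xi)-b_\eps\,\cK W_{n-2}\;,\qquad n\ge1\;.
\]
By the third fact, each $W_n$ converges as $\eps\downarrow0$. Its norm is at most $\Sigma_\eps^n$, where $\Sigma_\eps=C(1+\|Z_\eps\|)^k$ for some $C,k$ independent of $R$.

Let $\hat w_n=\mathcal RW_n$, which is the coefficient of $\un$ in $W_n$, and let $\hat w_n=0$ for $n<0$. By induction, the coefficient of $\tau_i\in\mathcal U$ in $W_n$ is $\hat w_{n-i}$. The second fact then gives
\[
\mathcal R(W_{n-1}\Xi)=\zeta_\eps\hat w_{n-1}-(c_\eps-b_\eps)\hat w_{n-2}-\tilde c_\eps\hat w_{n-4}\;.
\]
So the $\hat w_n$ satisfy \eqref{Eq:Rec}, and $\hat w_n=w_{n,\eps}$. The norm of $\mathcal D^{7/4}$ controls the supremum of the coefficient of $\un$, which completes the proof.
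\end{proof}

\end{document}
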